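\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\del}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\ps}{\mathrm{ps}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Dax}{Dax}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ks}{ks}

\begin{document}

\title[Mapping class groups of $4$-manifolds]{Mapping class groups of topological $4$-manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
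We prove that the topological mapping class group of a closed orientable $4$-manifold with finite fundamental group is finitely generated. When there is boundary, the map to the group of homotopy automorphisms has finitely generated kernel and image of finite index. The proof compares the different ways in which Freedman's theorem can trivialize an $h$-cobordism. Its main ingredient is a uniqueness theorem for the discs given by the disc embedding theorem, valid over any good group.
\end{abstract}

\maketitle

\section{Introduction}

Kreck \cite{Kreck} proved that an $h$-cobordism between closed simply-connected $4$-manifolds is determined by the isometry it induces, and Goh \cite{Goh} extended this classification to manifolds with boundary. Such a classification determines homeomorphisms up to pseudoisotopy. For simply-connected manifolds pseudoisotopy implies isotopy, by Perron and Quinn \cite{Perron,Quinn} (see also \cite{GGHKP}). The outcome is a computation of the topological mapping class group, which in the presence of boundary is due to Orson-Powell \cite{OP}.

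For other fundamental groups the first step can sometimes still be carried out \cite{SW,HK}, but the second is false. Budney-Gabai \cite{BG} showed that the topological mapping class group of $S^1\times D^3$ is not finitely generated. Galvin-Nonino \cite{GN} and Cha \cite{Cha} found many further homeomorphisms that are pseudoisotopic but not isotopic to the identity. These results bound mapping class groups from below. We give a bound from above when the fundamental group is finite.

For a compact oriented $4$-manifold $M$, let $\Gamma(M)$ be the group of orientation preserving homeomorphisms fixing $\del M$, up to isotopy rel.\ boundary. Let $\hAut(M,\del M)$ be the corresponding group of homotopy equivalences, up to homotopy rel.\ boundary.

\begin{thm}\label{main}
Let $M$ be a compact oriented topological $4$-manifold with finite fundamental group.
\begin{enumerate}
\item The map $\Gamma(M)\to\hAut(M,\del M)$ has finitely generated kernel, and its image has finite index.
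\item If $M$ is closed, then $\pi_0\Homeo(M)$ is finitely generated.
\end{enumerate}
\end{thm}

\begin{rmk}
The finiteness of $\pi_1(M)$ cannot be dropped from (1), by \cite{BG}. The smooth analogue is false even for simply-connected manifolds \cite{Baraglia,Konno}. In dimensions at least six, finite generation is known by work of Sullivan, Triantafillou and Bustamante-Krannich-Kupers \cite{Sullivan,Tri,BKK}. We know of no earlier proof of (2) for any closed $4$-manifold with nontrivial fundamental group. We do not compute the groups, and we do not show that they are finitely presented.
\end{rmk}

The main ingredient concerns discs, and we state it loosely here; precise definitions are in Sections \ref{whitney} and \ref{discs}. A disc is \emph{negligible} if removing it does not change the fundamental group. An \emph{even dual} is a class in $\pi_2$ with even self-intersection number that meets the disc algebraically once. Gabai's \emph{self-referential move} \cite{GabaiSR} tubes a disc to the boundary of a small $3$-ball, along an arc that first passes once through that ball. We call two discs \emph{equivalent} if they are related by isotopies and self-referential moves.

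\begin{thm}\label{discthm}
Let $X$ be a compact oriented $4$-manifold whose fundamental group is good and has $t<\infty$ elements of order two. Let $D\subset X$ be a negligible disc with an even dual. Then the negligible discs homotopic to $D$ rel.\ boundary form at most $2^t$ equivalence classes. In particular, they are all equivalent if $\pi_1(X)$ has no $2$-torsion.
\end{thm}

\begin{rmk}
Freedman-Quinn \cite[Chapter 10]{FQ} treat the uniqueness of such discs up to concordance. The light bulb theorems \cite{GabaiSR,KT,CK} give isotopies, but require an embedded dual sphere common to the two discs. Self-referential moves cannot be omitted from the statement, since they can change the isotopy class \cite{GabaiSR,CK}.
\end{rmk}

We prove Theorem \ref{discthm} by applying the light bulb theorem of Kosanovi\'c-Teichner after connected sum with copies of $S^2\times S^2$, and then removing the summands. If $A$ and $B$ are the two spheres in a summand, a disc can be brought back to $X$ by Whitney moves that clear it off $A$, or by Whitney moves that clear it off $B$. We show that the results are equivalent. An isotopy breaks into pieces that each miss $A$ or miss $B$, and each piece leaves one of the two results unchanged.

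For Theorem \ref{main} we follow Quinn \cite{Quinn} in describing a pseudoisotopy by two systems of Whitney discs in the middle level of an $h$-cobordism; Singh \cite{Singh} used this description for general fundamental groups. Quinn shows that in the simply-connected case the two systems give the same product structure. We show instead that one can pass between them by changing two discs at a time. This leaves finitely many middle levels to consider, and Theorem \ref{discthm} handles each of them. The classification of $h$-cobordisms is used when we compare topological and smooth pseudoisotopies.

\subsection*{Organization}
Section \ref{whitney} collects the tools for constructing Whitney discs, and Section \ref{discs} proves Theorem \ref{discthm}. In Section \ref{products} we show that the homeomorphisms which become trivial after stabilization lie in a finitely generated group. In Section \ref{pseudo} we show that they have finite index among those pseudoisotopic to the identity. Section \ref{proof} assembles the proof of Theorem \ref{main}.

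\subsection*{Conventions}
Unless we say otherwise, $4$-manifolds are topological, compact, connected and oriented. Homeomorphisms preserve orientation, and homeomorphisms and isotopies are the identity near the boundary. We write $X_k$ for $X\#k(S^2\times S^2)$. Submanifolds are locally flat and carry normal bundles, and transversality refers to these. We use freely the existence and uniqueness of normal bundles and transversality \cite[Chapter 9]{FQ}, isotopy extension \cite{EK}, and the fact that homotopic arcs in a $4$-manifold are isotopic. Good groups are as in \cite{FQ}; finite groups are good.

\section{Whitney discs}\label{whitney}

\subsection{Negligible surfaces}
Let $Y$ be a $4$-manifold, $\pi=\pi_1(Y)$ and $\Lambda=\ZZ\pi$. By a \emph{surface} we mean a compact, connected, oriented, planar, properly embedded surface whose fundamental group maps trivially to $\pi$. A \emph{system} is a finite union of disjoint surfaces. Each surface is joined to the basepoint by a path. A transverse intersection point then has a sign and a \emph{label} in $\pi$, and their sum is the intersection number $\lambda\in\Lambda$. A class in $\pi_2(Y)$ is \emph{even} if its integer self-intersection number is even, or equivalently if it is represented by a framed immersed sphere.

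If $L$ is a union of $r$ transverse surfaces, duality gives an exact sequence
\begin{equation}\label{seq}
H^1(L,\del L;\Lambda)\to H_2(Y\sm L;\Lambda)\to\pi_2(Y)\xrightarrow{\ \lambda\ }\Lambda^r\to H_1(Y\sm L;\Lambda)\to0.
\end{equation}
A \emph{dual} to one of the surfaces is a class that has intersection number $1$ with it and $0$ with the others.

We call $L$ \emph{negligible} if $\pi_1(Y\sm L)\to\pi$ is an isomorphism, that is, if its meridians are nullhomotopic in $Y\sm L$. In that case \eqref{seq} shows that every dual is represented by an immersed sphere meeting $L$ once. It also shows that every class orthogonal to $L$ comes from $\pi_2(Y\sm L)$, and does so uniquely if $L$ is a system of discs and spheres.

A finger move between two surfaces of $L$ changes $\pi_1(Y\sm L)$ by killing a commutator of their meridians, and any such commutator can be killed in this way \cite{Casson}. In particular, finger moves preserve negligibility. The next lemma is Casson's trick.

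\begin{lemma}\label{casson}
Let $L=L_1\cup L_2$ be a union of transverse surfaces, each of which has a dual. If $L_1$ and $L_2$ are negligible, then finitely many finger moves of $L_1$ into $L_2$ make $L$ negligible.
\end{lemma}
\begin{proof}
Let $K$ be the kernel of $\pi_1(Y\sm L)\to\pi$, and let $K_i$ be the normal closure of the meridians of $L_i$. Since $L_1$ and $L_2$ are negligible, $K=K_2=K_1$. By \eqref{seq}, $K$ is perfect, so $K=[K_1,K_2]$. Now $K$ is normally generated by finitely many meridians. Each is a finite product of conjugates of commutators between a meridian of $L_1$ and a meridian of $L_2$, or of their inverses. Kill these commutators by finger moves.
\end{proof}

\subsection{Existence of Whitney discs}
We use the disc embedding theorem in the following form. The self-intersection number $\lambda(u,u)$ of a disc is computed with a given framing of its boundary. If it vanishes, then $u$ is homotopic to a framed immersion with $\mu(u)=0$.

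\begin{thm}[{\cite[Section 5.1]{FQ}, \cite{PRT}, \cite[Theorem 1.2]{KPRT}}]\label{det}
Suppose that $\pi$ is good. Let $u_1,\dots,u_n$ be properly immersed discs in $Y$ with disjoint, embedded, framed boundaries. Suppose that they have even duals and that $\lambda(u_i,u_j)=0$ for all $i,j$. Then they are homotopic rel.\ boundary to a negligible system of discs over which the framings extend.
\end{thm}

Let $L$ be negligible, with exterior $X$. The Clifford torus at an intersection point of $L$ has trivial image in $\pi_1(X)$, so it defines a \emph{Clifford class} in $H_2(X;\Lambda)=\pi_2(X)$. This class comes from $\del X$, so it is orthogonal to all of $\pi_2(X)$, and in particular it is even. Suitably based, it has intersection number $1$ with any disc in $X$ whose boundary is a Whitney circle through that point.

From now on, Whitney discs are embedded and framed, and their interiors miss the two systems whose intersections they pair.

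\begin{lemma}\label{exist}
Suppose that $\pi$ is good. Let $S$ and $T$ be transverse systems such that $S\cup T$ is negligible and the surfaces of $T$ have even duals, orthogonal to $S$. Suppose that some points of $S\cap T$ are paired by disjoint Whitney arcs, the points of each pair having equal labels and opposite signs. Then these arcs bound disjoint Whitney discs $U$ such that $S\cup T\cup U$ is negligible.
\end{lemma}
\begin{proof}
Let $X$ be the exterior of $S\cup T$. Since $\pi_1(X)=\pi$, the Whitney circles bound immersed discs $u_i$ in $X$. Give their boundaries the Whitney framing. If $u_i$ has odd self-intersection number, perform a boundary twist about $T$ and remove the new intersection by tubing into an even dual. This changes the parity. The Clifford classes are even duals to the $u_i$, and by adding multiples of them we arrange that $\lambda(u_i,u_j)=0$ for all $i,j$. Now apply Theorem \ref{det} in $X$.
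\end{proof}

\begin{cor}\label{trick}
Suppose that $\pi$ is good. Let $S$ and $T$ be negligible systems with disjoint boundaries and $\lambda(S,T)=0$. Suppose that the surfaces of $S\cup T$ have duals, and that those for $T$ are even. Then $S$ is isotopic rel.\ boundary to a system disjoint from $T$.
\end{cor}
\begin{proof}
Apply Lemma \ref{casson} and Lemma \ref{exist}, and perform the Whitney moves.
\end{proof}

\subsection{Factoring isotopies}
Let $T_0$ and $T_1$ be disjoint systems in $Y$. Let $\mathcal G_i$ be the group of homeomorphisms that are isotopic to the identity by an isotopy supported away from $T_i$.

\begin{lemma}\label{factor}
Let $F$ be isotopic to the identity, and let $S$ be a system such that $S$ and $F(S)$ are transverse to $T_0\cup T_1$. Then $F=p_m\cdots p_1$, where each $p_j$ lies in $\mathcal G_0$ or $\mathcal G_1$ and each $p_j\cdots p_1(S)$ is transverse to $T_0\cup T_1$.
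\end{lemma}
\begin{proof}
By \cite[Theorem 5.1]{EK}, a homeomorphism close enough to the identity has the form $p''p'$ with $p'\in\mathcal G_0$ and $p''\in\mathcal G_1$. Choose homeomorphisms $F_0=\mathrm{id},F_1,\dots,F_r=F$ along the isotopy, with consecutive ones close together. Perturb the intermediate ones so that each $F_i(S)$ is transverse to $T_0\cup T_1$, and write $F_{i+1}F_i^{-1}=p''p'$. The system $p'F_i(S)$ agrees with $F_i(S)$ near $T_0$ and with $F_{i+1}(S)$ near $T_1$, so it is transverse to both.
\end{proof}

\section{Uniqueness of discs}\label{discs}

In this section we prove Theorem \ref{discthm}. Throughout, $\pi=\pi_1(X)$ is good.

\subsection{Self-referential moves}
Let $D\subset X$ be a disc and let $\beta$ be a $3$-ball disjoint from $D$. Choose an arc from $D$ to $\del\beta$ whose interior misses $D\cup\del\beta$ and crosses $\beta$ transversely once. Tubing $D$ to $\del\beta$ along this arc is a \emph{self-referential move}. It does not change the homotopy class of $D$.

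After shrinking $\beta$, the move is supported in a thin neighborhood of a graph attached to $D$. General position therefore has the following consequences.
\begin{enumerate}[i)]
\item The support can be isotoped off any other given surfaces, and off the support of another move. So two moves commute, and finitely many equivalent discs can be made isotopic by applying moves to each of them. No inverse moves are needed.
\item If $D$ is negligible, so is the new disc, because a nullhomotopy of a meridian can be made to miss the support.
\item Suppose that $\pi$ is finite and that $U$ is a negligible system of discs. Then, up to isotopy, there are only finitely many moves on a disc of $U$ that are supported away from the other discs. Indeed, the graph is determined by its homotopy class in $X\sm U$, and there are finitely many choices of framing and orientation.
\end{enumerate}

\subsection{Removing a stabilization}

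\begin{prop}\label{destab}
Two negligible discs in $X$ that are equivalent in $X\#(S^2\times S^2)$ are equivalent in $X$.
\end{prop}

Write $N=X\#(S^2\times S^2)$, and let $A$ and $B$ be the two spheres of the summand, meeting at the point $z$. Let $N_A$ and $N_B$ be the results of surgery on $A$ and on $B$. Both are obtained from the exterior of $A\cup B$ by filling in a ball, and we identify both with $X$ in this way.

In this subsection $D$ denotes a negligible disc in $N$, transverse to $A\cup B$, with $\lambda(D,A)=\lambda(D,B)=0$. Let $U$ be a collection of disjoint Whitney discs pairing all the points of $D\cap A$; they may meet $B$. The Whitney moves give a disc $D^U\subset N\sm A\subset N_A=X$. We call $U$ an \emph{$A$-system} if $D^U$ is negligible in $X$, or equivalently if $D\cup A\cup U$ is negligible in $N$. We then write $[U]$ for the equivalence class of $D^U$ in $X$. We define $B$-systems in the same way.

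\begin{lemma}\label{clear}
If $D\cup A\cup B$ is negligible, then for every $A$-system $U$ there is an $A$-system $U'$ disjoint from $B$ with $[U']=[U]$.
\end{lemma}
\begin{proof}
We may assume that $\del U$ misses $B$. We first arrange that $\lambda(U,B)=0$.

View $D$ as obtained from $D^U$ by thin finger moves along arcs ending on $A$, so that $U$ consists of the small discs at the fingertips. Take a tubular neighborhood $A\times D^2$ that misses $D^U$ and meets the arcs radially. Let $a=A\times\{w\}$ be a parallel copy of $A$ that misses the arcs, and hence misses $D\cup U$. Tube a disc $U_j$ into $a$ along an arc $\tau$, which leaves $A\times D^2$ radially and later returns to $a$ from the outside. The result is a new collection $\widetilde U$ of disjoint Whitney discs. Since $\lambda(a,B)=1$, we can change $\lambda(U_j,B)$ by any $\pm g$ through the choice of $\tau$ and of the orientation of $a$.

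A Whitney move uses two parallel copies of the Whitney disc, and these lie on opposite sides of $A$. Hence $D^{\widetilde U}$ is obtained from $D^U$ by tubing it to two parallel copies $a_+,a_-$ of $a$. The two guiding arcs follow the $j$th finger, pass $A$ on opposite sides, and then follow $\tau$. In $N_A$ the spheres $a_\pm$ bound disjoint parallel $3$-balls $\beta_\pm$, each of which is crossed once by a small meridian of $A$. We may place them so that the arc to $a_+$ misses the interiors of both balls and the arc to $a_-$ crosses each ball once. Tubing to $a_+$ then changes $D^U$ by an isotopy, and the subsequent tubing to $a_-=\del\beta_-$ is a self-referential move. So $\widetilde U$ is an $A$-system and $[\widetilde U]=[U]$. By repeating this we reach $\lambda(U,B)=0$.

Now let $Y$ be the exterior of $D\cup A$. Both $U$ and $B\cap Y$ are negligible in $Y$. Clifford classes at points of $D\cap A$ are duals to the discs of $U$, and a sphere $a$ as above is an even dual to $B\cap Y$. By Corollary \ref{trick}, $U$ can be isotoped off $B$ in $Y$. This does not change $[U]$.
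\end{proof}

\begin{lemma}\label{agree}
If $D\cup A\cup B$ is negligible, then $A$-systems and $B$-systems exist, and they all determine the same class.
\end{lemma}
\begin{proof}
Apply Lemma \ref{exist} in the exterior of $A$, where a parallel copy of $A$ is an even dual to $B$. We obtain a $B$-system $W$, disjoint from $A$, such that $D\cup A\cup B\cup W$ is negligible. By symmetry it suffices to show that $[U]=[W]$ for every $A$-system $U$.

The Whitney moves along $W$ extend to an ambient isotopy supported away from $A$. It carries $U$ to an $A$-system for $D^W$ with the same class. The union $D^W\cup A\cup B$ is negligible, so by Lemma \ref{clear} there is an $A$-system $U'$ for $D^W$ that misses $B$ and has $[U']=[U]$. The disc $(D^W)^{U'}$ misses both $A$ and $B$. It represents $[U']$ by definition. It also represents $[W]$, because it is isotopic to $D^W$ in $N\sm B$.
\end{proof}

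\begin{proof}[Proof of Proposition \ref{destab}]
Given $D$, use Lemma \ref{casson} to add fingers into $A\cup B$ until the union is negligible. Let $\delta(D)$ be the class given by Lemma \ref{agree}. A further finger into $B$ carries an $A$-system to an $A$-system with the same class, and likewise with $A$ and $B$ exchanged. Any two choices of fingers can be combined, so $\delta(D)$ is well defined.

The class $\delta(D)$ can be described using $A$ alone. By Lemmas \ref{casson} and \ref{exist}, after some finger moves into $A$ there is an $A$-system $U$. We claim that $\delta(D)=[U]$. To see this, add more fingers into $A\cup B$, along arcs missing $U$, until the union is negligible. Then $U$, together with the small Whitney discs of the new fingers into $A$, is an $A$-system with the same class.

It follows that $\delta(p(D))=\delta(D)$ whenever $p$ is isotopic to the identity away from $A$ and $p(D)$ is transverse to $A\cup B$. The same holds with $B$ in place of $A$.

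Now suppose that $D$ and $D'$ are isotopic, and both are transverse to $A\cup B$. By general position the isotopy may be taken to miss $z$. It then extends to an ambient isotopy supported in the exterior of a small ball around $z$. In this exterior $A$ and $B$ are disjoint, so Lemma \ref{factor} gives $\delta(D)=\delta(D')$.

A self-referential move on $D$ can be supported away from $A$, $B$, the fingers and $U$. It then changes $D^U$ by a self-referential move. Hence $\delta(D)$ depends only on the equivalence class of $D$ in $N$. Finally, if $D$ comes from a negligible disc in $X$, then the empty collection is an $A$-system, and $\delta(D)$ is the class of that disc.
\end{proof}

\subsection{Uniqueness after stabilization}
We use the smooth light bulb theorem for discs. It is stated for compact manifolds, and passes to noncompact ones by exhaustion. Write $\ZZ[\pi\sm1]^\sigma$ for the subgroup of $\ZZ[\pi\sm 1]$ fixed by $g\mapsto g^{-1}$.

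\begin{thm}[{\cite[Theorem 1.1]{KT}, \cite{GabaiSR}}]\label{lbt}
Let $Y$ be a smooth oriented $4$-manifold with fundamental group $\pi$. Fix a circle in $\del Y$ that meets a sphere in $\del Y$ transversely once. For smooth discs $D,D'$ bounded by this circle and homotopic rel.\ boundary, there is an invariant $\Dax(D,D')$ in a quotient of $\ZZ[\pi\sm1]^\sigma$. It is additive, and it vanishes if and only if $D$ and $D'$ are smoothly isotopic. For each $g\neq1$ and each sign, a self-referential move changes it by $\pm(g+g^{-1})$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{discthm}]
Let $D_0,\dots,D_m$ be negligible discs homotopic to $D$. By Proposition \ref{destab}, it suffices to show that they lie in at most $2^t$ classes in some $X_k$. We may assume that they share a boundary collar.

We first find a common dual sphere. Represent the even dual by a framed immersed sphere $G$ that meets $D_0$ only at a point $x$ of the collar. Suppose that $G$ meets $D_0,\dots,D_{i-1}$ only at $x$. The other points of $G\cap D_i$ cancel in pairs. Since $D_i$ is negligible, a pair has an immersed Whitney disc with interior disjoint from $D_i$, and we can frame it by boundary twists about $G$. Remove its intersections with each $D_j$, $j<i$, by pushing $D_j$ over the edge that lies on $D_i$. This is an isotopy of $D_j$. Now push $G$ across the disc, which creates no new intersections with $D_0,\dots,D_i$. By induction, $G$ meets every $D_i$ only at $x$.

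Next we make $G$ embedded. Near each double point of $G$, add an $S^2\times S^2$ summand. Tube one sheet into the first sphere of the summand, and remove the double point by tubing the other sheet into the second sphere. Then add one more summand and tube $G$ into its first sphere. Now $G\subset X_k$ is embedded, has trivial normal bundle, and is negligible, because the last summand provides a dual sphere.

Let $Y$ be the exterior of the union of $G$ and an arc in the common collar from $x$ to $\del X$. Then $\pi_1(Y)=\pi$. The $D_i\cap Y$ are discs with a common boundary, which meets a parallel copy of $G$ in $\del Y$ once. They are homotopic in $Y$, because $\pi_2(Y)\to\pi_2(X_k)$ is injective.

Push their boundaries slightly apart and put the discs in general position. A neighborhood of their union with $\del Y$ has a smooth structure in which they are all smooth. By \cite[Section 8.2]{FQ}, this structure extends over the complement of a point in $Y$. Bring the boundaries back together by smooth isotopies, and apply Theorem \ref{lbt}. It shows that $D_i$ and $D_j$ are equivalent whenever $\Dax(D_i,D_0)$ and $\Dax(D_j,D_0)$ agree modulo the elements $g+g^{-1}$. The quotient of $\ZZ[\pi\sm1]^\sigma$ by these elements is $(\ZZ/2)^t$.
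\end{proof}

\section{Product structures on $h$-cobordisms}\label{products}

In this section and the next, $M$ has nonempty boundary and finite fundamental group $\pi$, with basepoint on $\del M$. We form $M_k$ by taking connected sums in a collar of $\del M$, so that there are homomorphisms $\Gamma(M)\to\Gamma(M_k)$. Let $P(M)$ be the union of their kernels. Let $\Gamma^{\ps}(M)\subset\Gamma(M)$ be the subgroup of classes pseudoisotopic to the identity. Our aim here is the following.

\begin{thm}\label{fg}
There is a finitely generated group $Q(M)$ with $P(M)\subset Q(M)\subset\Gamma^{\ps}(M)$.
\end{thm}

\subsection{Configurations}
Let $B\subset N$ be a negligible system of spheres with trivial normal bundles, and let $N_B$ be the result of surgery on it. A homeomorphism $\varphi\colon N\to N'$ taking $B$ to $B'$ induces a homeomorphism $\varphi_B\colon N_B\to N'_{B'}$. Its isotopy class does not depend on any choices, and is unchanged by isotopies through such maps. Indeed, by isotopy extension any ambiguity is supported near the surgery circles. These are nullhomotopic, so they lie in a ball, and the Alexander trick applies.

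\begin{defn}
A \emph{configuration} $(N,A,B,\iota)$ consists of the following:
\begin{enumerate}[i)]
\item a $4$-manifold $N$;
\item transverse negligible systems $A=A_1\cup\dots\cup A_k$ and $B=B_1\cup\dots\cup B_k$ of spheres with trivial normal bundles, such that $\lambda(A_i,B_j)=\delta_{ij}$;
\item a homeomorphism $\iota\colon N_B\to M$.
\end{enumerate}
A \emph{Whitney system} is a collection $U$ of disjoint Whitney discs that pair all the points of $A\cap B$, except for one point of each $A_i\cap B_i$. Two Whitney systems are \emph{isotopic} if they are related by an ambient isotopy preserving $A$ and $B$.
\end{defn}

The Whitney moves along $U$ isotope $A$ to a system $A^U$ that is geometrically dual to $B$. The exterior of $A^U\cup B$ is the complement of $k$ balls in both $N_{A^U}$ and $N_B$. We therefore obtain a homeomorphism
\[h_U\colon N_A\to N_B,\]
whose isotopy class depends only on the isotopy class of $U$. The complement of $A\cup B\cup U$ is, up to homotopy, the same exterior with some arcs removed. So $A\cup B\cup U$ is automatically negligible.

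For two Whitney systems in the same configuration, put
\[q(U,W)=\iota\,h_W\,h_U^{-1}\,\iota^{-1}\in\Gamma(M).\]
We define $Q(M)$ to be the subgroup generated by all these elements, for all configurations. Attaching $3$-handles to $N\times[0,1]$ along $A\times\{1\}$ and $B\times\{0\}$ gives an $h$-cobordism, and $h_U$ and $h_W$ come from two product structures on it. Hence $Q(M)\subset\Gamma^{\ps}(M)$.

A configuration with a Whitney system is determined by a small amount of data.

\begin{lemma}\label{normal}
Let $U$ and $U'$ be Whitney systems for $(N,A,B,\iota)$ and $(N',A',B',\iota')$. Let $\gamma\colon A\cup B\to A'\cup B'$ be a homeomorphism that takes $A_i$ to $A_i'$ and $B_j$ to $B_j'$, preserves orientations, signs and labels, and takes the Whitney arcs of $U$ to those of $U'$. Then there is a homeomorphism $\varphi\colon N\to N'$ such that
\begin{enumerate}[i)]
\item $\varphi$ takes $A_i,B_j,U$ to $A_i',B_j',U'$, respects the based homotopy classes of the spheres, and is a bundle map near them;
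\item $\iota'\varphi_B$ is isotopic to $\iota$;
\item $\varphi$ restricts on $A\cup B$ to $\gamma\circ\theta$, where $\theta$ is a product of Dehn twists around some of the Whitney arcs in $A$, each taken once.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\iota$ identifies the exterior of $A^U\cup B$ with the complement of $k$ balls in $M$, each joined to the basepoint by a path. Any two such collections of balls are isotopic, compatibly with the homotopy classes of the paths. This gives a homeomorphism that takes $A^U\cup B$ to $(A')^{U'}\cup B'$ and satisfies ii). By isotoping along the spheres, we arrange that it agrees on them with the map induced by $\gamma$.

The pair $(A,U)$ is recovered from $A^U$ by finger moves along framed arcs, and likewise for $(A',U')$. Corresponding arcs now have the same endpoints and the same labels. They are therefore homotopic in the exterior of the spheres, and hence isotopic. Each arc has two framings relative to its ends, and a full twist of its foot on $A^U$ exchanges them. After inserting these twists where needed, the fingers and their Whitney discs match.
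\end{proof}

A map $\gamma$ as in the lemma exists whenever the two configurations have the same $k$ and, for all $i,j$, the same number of points in $A_i\cap B_j$ with each sign and label.

\subsection{Stably trivial homeomorphisms}

\begin{prop}\label{PinQ}
$P(M)\subset Q(M)$.
\end{prop}
\begin{proof}
Let $(N,A,B,\iota)$ be a configuration. By Lemmas \ref{casson} and \ref{exist}, it has a Whitney system $U$ after some finger moves of $A$. Composing $\iota h_U$ with the identification given by the finger moves, we get a homeomorphism $N_A\to M$. Let $\delta(A,B)$ be its class modulo isotopy and postcomposition with $Q(M)$.

This class is independent of $U$ by the definition of $Q(M)$. If we add a finger along an arc missing $U$, then $U$ and the Whitney disc of the new finger give the same homeomorphism. So $\delta(A,B)$ is well defined, and it is invariant under finger moves and their inverses. If $p$ is isotopic to the identity away from $B$, then $p_B$ is isotopic to the identity, and so
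\begin{equation}\label{natural}
\delta(p(A),B)\circ p_A=\delta(A,B).
\end{equation}

Let $B'$ be a parallel copy of $B$, and let $B\times[0,1]$ be the slab between them. Sliding along the slab identifies $N_{B\times\{s\}}$ with $N_B$ for all $s$. We claim that $\delta(A,B)=\delta(A,B')$ when $A$ is transverse to both.

By \eqref{natural} we may change $A$ by isotopies supported away from $B\cup B'$. So we may assume that $A$ is transverse to the slab, and that it meets the slab in a smooth $1$-manifold on which the height function is Morse with distinct critical values. Between critical values, the pair $(A,B\times\{s\})$ changes by an ambient isotopy. At a critical value it changes by a finger move or its inverse. This proves the claim.

Now let $N=M_k$ with its standard spheres $A$ and $B$, so that $N_A=M=N_B$ and $\delta(A,B)$ is the class of the identity. Suppose that the extension $F$ of $f\in\Gamma(M)$ to $N$ is isotopic to the identity. Factor $F$ by Lemma \ref{factor}, with $S=A$, $T_0=B$ and $T_1=B'$. For each factor we can apply \eqref{natural} with either $B$ or $B'$, and the claim lets us switch between them. We conclude that $\delta(F(A),B)\circ F_A=\delta(A,B)$. Since $F(A)=A$ and $F_A=f$, this says that $f\in Q(M)$.
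\end{proof}

\subsection{Changing two discs at a time}

\begin{prop}\label{local}
Any two Whitney systems $U,W$ for a configuration are joined by a sequence of Whitney systems in which consecutive terms are isotopic or differ in at most two discs.
\end{prop}
\begin{proof}
We change $U$ so that it matches $W$ first in its arcs, then in its homotopy classes, and finally up to isotopy.

\emph{Arcs.} Suppose we are given new Whitney arcs in place of those of one or two discs of $U$, disjoint from the remaining arcs. Then they can be realized without changing the remaining discs. Indeed, perform the Whitney moves along the remaining discs, apply Lemma \ref{exist}, and perturb the new discs off the finger arcs.

Two pairings of the intersection points differ by transpositions of positive points that lie on the same spheres and have the same label. Each transposition affects at most two discs. So we may assume that $U$ and $W$ pair the same points.

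On each sphere, marked at the intersection points, the two arc systems now differ by a pure mapping class. Place the marked points on a line, with the arcs of $U$ joining consecutive points. The pure mapping class group is generated by twists around semicircles that join two marked points above the line, and each such twist moves at most two arcs of $U$. If $\gamma_1\cdots\gamma_r$ is a word in these generators and their inverses, then the images of the arc system under $\gamma_1\cdots\gamma_{i-1}$ and $\gamma_1\cdots\gamma_i$ differ in at most two arcs. So we may assume that $U$ and $W$ have the same arcs. Their collars may still twist differently around $A$ and $B$.

\emph{Homotopy classes.} Let $X$ be the exterior of $A\cup B$. Write $u_i$ and $w_i$ for the classes of the discs in $X$, and $c_i$ for the Clifford class at the positive corner of the $i$th pair. Suppose we replace one or two of the $u_i$ by new classes, with boundaries over the same arcs, so that all the intersection numbers still vanish. The new classes are represented in the exterior of the unchanged discs, where the $c_i$ are still even duals. By Theorem \ref{det} they are realized by a Whitney system containing the unchanged discs.

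For $i=1,\dots,n$ in turn, replace $u_i$ by
\[w_i-\sum_{j\neq i}\lambda(w_i,u_j)\,c_j,\]
where $u_j$ denotes the current $j$th class. This is orthogonal to the other $u_j$, and its self-intersection number is $\lambda(w_i,w_i)=0$. At the end the boundaries agree with those of $W$, and $u_i=w_i+\sum_{j\ne i}m_{ij}c_j$ for some $m_{ij}\in\Lambda$. The condition $\lambda(u_i,u_j)=0$ reads $m_{ij}+\overline{m_{ji}}=0$. So we can delete the two terms $m_{ij}c_j$ and $m_{ji}c_i$ together, one pair $\{i,j\}$ at a time. Then $u_i=w_i$ for all $i$.

\emph{Isotopy.} Now $W_1$ has zero intersection number with $U_2,\dots,U_n$, and the $c_i$ are even duals. By Corollary \ref{trick}, after an isotopy of $W$ the disc $W_1$ misses $U_2,\dots,U_n$. Replace $U_1$ by $W_1$, and repeat the argument in the exterior of $W_1$.
\end{proof}

\begin{cor}\label{finitely}
The group $Q(M)$ is generated by the elements $q(U,W)$ coming from finitely many configurations.
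\end{cor}
\begin{proof}
We have $q(U',U'')\,q(U,U')=q(U,U'')$. By Proposition \ref{local}, it suffices to consider systems $U,W$ that differ in at most two discs. Performing the Whitney moves along their common discs does not change $q(U,W)$. Neither does replacing a neighborhood of $A_i\cup B_i$ by a ball, when this pair meets no other sphere and $A_i\cap B_i$ is a single point. We are left with at most two Whitney discs and $k\le4$. Since $\pi$ is finite, Lemma \ref{normal} shows that there are finitely many such configurations, up to homeomorphism compatible with $\iota$.
\end{proof}

\subsection{Finite generation}

\begin{prop}\label{oneconfig}
For a fixed configuration, the elements $q(W,W')$ lie in a finitely generated subgroup of $Q(M)$.
\end{prop}
\begin{proof}
Fix a Whitney system $U$ with $n$ discs, and let $X$ be the exterior of $A\cup B$. Let $G$ be the group of homeomorphisms $\varphi$ of $N$ that preserve each $A_i$ and $B_j$, fix their classes in $\pi_2(N)$, are bundle maps near them, and have $\varphi_B$ isotopic to the identity. By Lemma \ref{normal}, $G$ acts transitively on Whitney systems. Define a homomorphism
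\[d\colon G\to\Gamma(M),\qquad d(\varphi)=\iota\,h_U\,\varphi_A\,h_U^{-1}\,\iota^{-1}.\]
Since $h_{\varphi(U)}=\varphi_B\,h_U\,\varphi_A^{-1}$, we have $q(U,\varphi(U))=d(\varphi)^{-1}$. So $d(G)$ lies in $Q(M)$ and contains every $q(W,W')$.

The map $d$ is trivial on the subgroup $S$ of those $\varphi$ for which $\varphi(U)$ is isotopic to $U$. Call a subgroup of $G$ \emph{small} if it lies in a subgroup generated by $S$ and finitely many other elements. It suffices to show that $G$ is small. We pass successively to subgroups $G_0\supset G_1\supset G_2$.

\emph{The action on the spheres.} Mark the spheres at the intersection points, and let $G_0$ be the kernel of the map from $G$ to the product of their mapping class groups. If $\gamma$ is a pure element of this product, then by Lemma \ref{exist} the images under $\gamma$ of the arcs of $U$ bound a Whitney system. By Lemma \ref{normal}, the image of $G$ contains $\gamma\theta$ for some $\theta$ in a fixed finite set. So the image has finite index, and is finitely generated. Hence $G$ is small if $G_0$ is.

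\emph{The action on the normal bundles.} Let $A^\circ$ and $B^\circ$ be the spheres with small discs around the marked points removed. After an isotopy preserving $A$ and $B$, an element of $G_0$ is the identity on $A\cup B$ and near the marked points. It then rotates the normal bundles, by a class in the finitely generated abelian group
\[H^1(A^\circ,\del A^\circ;\ZZ)\oplus H^1(B^\circ,\del B^\circ;\ZZ).\]
If this class vanishes, a further isotopy moves the element into the subgroup $G_1$ of maps supported in $X$. These isotopies amount to multiplication by elements of $S$. Hence $G_0$ is small if $G_1$ is.

\emph{The action on homotopy classes.} The group $G_1$ acts trivially on $\pi_1(X)$. Because it fixes the classes of the spheres, its lift to the universal cover fixes the preimage of $\del X$ pointwise. It acts on the finitely generated abelian group $H_2(X,\del U;\Lambda)$, preserving the filtration
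\[\ker\bigl(\pi_2(X)\to\pi_2(N)\bigr)\subset\pi_2(X)\subset H_2(X,\del U;\Lambda).\]
The first term comes from $\del X$, and the last quotient is $H_1(\del U;\Lambda)$, so the action on both is trivial. The middle quotient is the orthogonal complement of $A\cup B$ in $\pi_2(N)$. This maps isomorphically to $\pi_2(N_B)$, on which $G$ acts trivially. So $G_1$ acts unipotently, and its image is a finitely generated nilpotent group. Hence $G_1$ is small if the kernel $G_2$ of this action is.

\emph{Homotopic Whitney systems.} For $\varphi\in G_2$, the discs of $\varphi(U)$ are homotopic to those of $U$ rel.\ boundary. Call two Whitney systems \emph{equivalent} if they are related by isotopies in $X$ and by self-referential moves on one disc, supported away from the others. We claim that the systems homotopic to $U$ form at most $2^{nt}$ equivalence classes, where $t$ is the number of elements of order two in $\pi$.

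Take $m>2^{nt}$ such systems. The Clifford classes are even duals, so by Theorem \ref{discthm} at least $m/2^t$ of the systems have equivalent first discs. By property i) of self-referential moves, we can replace these systems by equivalent ones whose first discs coincide. In the exterior of that disc, the remaining discs are still negligible, have even duals, and are homotopic by \eqref{seq}. After $n$ such steps, two of the systems coincide. This proves the claim.

Choose $\varphi_1,\dots,\varphi_r\in G_2$ such that the $\varphi_i(U)$ represent all the classes met by the orbit $G_2\cdot U$. By property iii), there are finitely many self-referential moves $e$ on $U$ up to isotopy. For each, choose $\psi_e\in G$ taking $U$ to the result of $e$. Let $G'$ be generated by $S$, the $\varphi_i$ and the $\psi_e$. A move on $\varphi(U)$ gives a system isotopic to $\varphi\psi_e(U)$ for some $e$, and $\varphi\in G'$ if and only if $\varphi\psi_e\in G'$. So the orbit $G'\cdot U$ is a union of equivalence classes, and it contains $G_2\cdot U$. Since $S\subset G'$, it follows that $G_2\subset G'$.
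\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
We noted above that $Q(M)\subset\Gamma^{\ps}(M)$. Proposition \ref{PinQ} gives the other inclusion. Corollary \ref{finitely} and Proposition \ref{oneconfig} show that $Q(M)$ is finitely generated.
\end{proof}

\section{Pseudoisotopies}\label{pseudo}

We now compare pseudoisotopy with isotopy after stabilization.

\begin{thm}\label{index}
The subgroup $P(M)$ has finite index in $\Gamma^{\ps}(M)$.
\end{thm}

In the smooth category, Gabai proved that the only obstruction to stable isotopy lies in $\Wh_2(\pi)$, so our task is to reach that category. Freedman-Quinn \cite[Section 8.6]{FQ} smooth homeomorphisms stably up to pseudoisotopy (see \cite{Galvin}), but we need an isotopy. Cha-Kim \cite{CK} study this refinement under hypotheses on the fundamental group.

\begin{lemma}\label{smoothing}
Suppose that $M$ is smooth and that $f$ is pseudoisotopic to the identity. Then for some $k$, the extension of $f$ to $M_k$ is isotopic to a diffeomorphism.
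\end{lemma}
\begin{proof}
Let $R\subset M$ be a half-ball at the boundary on which $f$ is the identity. We take all connected sums inside $R$, obtaining $R_k\subset M_k$. Call a homeomorphism of $M_k$ \emph{local} if it is isotopic to one supported in $R_k$.

Say that smoothings of $M_k$ and $M_l$ are \emph{related} if, after smooth connected sums with copies of $S^2\times S^2$, some local homeomorphism is a diffeomorphism between them. A smooth summand can be moved anywhere in $R_k$ by a smooth isotopy, and in particular next to $\del M$. So the position of the summands is immaterial, and this is an equivalence relation.

Let $\sigma_0$ be the given smoothing and let $\sigma_1=f^*\sigma_0$. It suffices to show that these are related. For then $fu$ is a diffeomorphism of $M_k$ for some local $u$. Moreover $u$ is isotopic to a diffeomorphism, since $\Gamma(R_k)$ is the isometry group of the intersection form \cite{Quinn,OP}, and every isometry is realized smoothly \cite{WallDiff}.

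Choose smooth balls $O'\subset O$ in the interior of $R$, with common center $x$. The pseudoisotopy shows that $\sigma_0$ and $\sigma_1$ give homotopic lifts of the stable tangent bundle, rel.\ boundary. Since $M\sm\{x\}$ is connected and noncompact, they are sliced concordant there \cite[Section 8.7]{FQ}, \cite{LT}. That is, there is a smoothing of $(M\sm\{x\})\times[0,1]$, standard near $\del M\times[0,1]$, for which the projection is a submersion and whose slices $\sigma_s$ run from $\sigma_0$ to $\sigma_1$.

A \emph{filling} of $\sigma_s$ is a smoothing of some $M_k$, with the summands placed in $O'$, that agrees with $\sigma_s$ on a neighborhood of the complement of the interior of $O'$. We make three observations.

First, fillings exist, and can be chosen to agree with $\sigma_s$ outside any given ball around $x$. Indeed, cut off a small compact neighborhood $C$ of $x$ along a $\sigma_s$-smooth $3$-manifold. Near $\del C$ the lifts given by $\sigma_s$ and $\sigma_0$ are homotopic, and the latter extends over $C$. So the Kirby-Siebenmann invariant of $C$ vanishes, and a stabilization of $C$ is smoothable \cite[Section 8.6]{FQ}.

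Second, any two fillings of $\sigma_s$ are related. Take a round $3$-sphere in the open shell between $O'$ and $O$, and a compact connected $\sigma_s$-smooth neighborhood $Z$ of it in that shell. The sphere cuts $Z$ into two pieces, and both have zero Kirby-Siebenmann invariant by the same argument. So a stabilization of $Z$ has a smoothing in which the sphere is smooth. Any two smoothings of a compact oriented $4$-manifold are stably diffeomorphic rel.\ boundary \cite{Gompf}, \cite[Theorem 1.1 and Remark 1.3]{Galvin}. Hence, after stabilizing the shell, there is a $\sigma_s$-smooth $3$-sphere in it that encloses $O'$. In the two fillings this sphere bounds smooth simply-connected manifolds, which are homeomorphic once the numbers of summands agree. They are stably diffeomorphic by Wall's theorem \cite{WallSC}. Extending by the identity gives a local diffeomorphism.

Third, fillings of $\sigma_s$ and $\sigma_{s'}$ are related when $s'$ is near $s$. The projection is a submersion, so a small isotopy carries $\sigma_s$ to $\sigma_{s'}$ on the complement of a ball around $x$ smaller than $O'$. By isotopy extension, it carries a suitable filling of $\sigma_s$ to a filling of $\sigma_{s'}$.

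Since $\sigma_0$ and $\sigma_1$ are fillings of themselves, they are related.
\end{proof}

The obstruction to smoothing a pseudoisotopy, which appears in the next proof, is studied in detail in \cite{OPRW}.

\begin{proof}[Proof of Theorem \ref{index}]
We must show that $\Gamma^{\ps}(M)$ has finite image in $\varinjlim_k\Gamma(M_k)$. Let $E$ be the closed $E_8$-manifold. Since $E\#\overline E\cong\#^8(S^2\times S^2)$, an element of $\Gamma(M)$ that is stably trivial in $M\#E$ is stably trivial in $M$. Either $M$ or $M\#E$ is stably smoothable, so we may assume that $M$ is smooth.

By Lemma \ref{smoothing}, each element of the image is represented by a diffeomorphism of some $M_k$, together with a topological pseudoisotopy $F$ to it from the identity. By \cite{KS}, the only obstruction to smoothing $F$ rel.\ boundary is a class
\[\ks(F)\in H^3\bigl(M_k\times I,\del(M_k\times I);\ZZ/2\bigr)\cong H_2(M;\ZZ/2)\oplus H_2(R_k;\ZZ/2).\]
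It is additive under composition and compatible with stabilization.

The second component can be changed at will. Indeed, each $y\in H_2(R_k;\ZZ/2)$ corresponds to a smoothing of $R_k\times I$ rel.\ boundary. This is a smooth $h$-cobordism that is topologically a product. By the classification of $h$-cobordisms \cite{Kreck}, \cite[Theorem 1.1]{Goh}, it is diffeomorphic rel.\ boundary to the standard product. That diffeomorphism is a homeomorphism of $R_k\times I$ which fixes the boundary and has invariant $y$, and we can compose $F$ with it.

Consequently, two elements whose first components agree differ by a diffeomorphism that is smoothly pseudoisotopic to the identity. Since $H_2(M;\ZZ/2)$ is finite, such diffeomorphisms form a subgroup of finite index in the image.

A smooth pseudoisotopy has a Hatcher-Wagoner invariant in $\Wh_2(\pi)$, which is additive and compatible with stabilization \cite{HW}. If it vanishes, then the diffeomorphism is stably isotopic to the identity \cite[Theorem 2.5]{GabaiPI}. Finally, $\Wh_2(\pi)$ is a quotient of $K_2(\ZZ\pi)$, which is finite because $\pi$ is finite \cite{Kuku}.
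\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\Gamma^{\ps}(M)$ is finitely generated. If $\del M\neq\emptyset$, then by Theorems \ref{fg} and \ref{index} it contains the finitely generated group $Q(M)$ with finite index.

If $M$ is closed, let $M^\circ$ be the exterior of a ball $O$. A pseudoisotopy of $M$ takes $O\times I$ to a thickened arc in $M\times I$. After composing with an isotopy of $M$ that drags $O$ along a suitable framed path, this thickened arc is isotopic rel.\ ends to $O\times I$. So $\Gamma^{\ps}(M^\circ)\to\Gamma^{\ps}(M)$ is onto, and $\Gamma^{\ps}(M)$ is again finitely generated.

The rest is surgery theory, which applies because $\pi=\pi_1(M)$ is good \cite[Theorems 7.1A and 11.3A]{FQ}. We use that the groups $L^s_n(\ZZ\pi)$ are finitely generated, and finite for odd $n$ \cite{WallL}.

Let $\Gamma^h(M)$ be the kernel of $\Gamma(M)\to\hAut(M,\del M)$. By the $s$-cobordism theorem, the simple structure set of $M\times I$ rel.\ boundary, with its stacking operation, surjects onto $\Gamma^h(M)/\Gamma^{\ps}(M)$. This structure set lies in an exact sequence of groups between $L_6^s(\ZZ\pi)$ and the normal invariants of $M\times I$. Both are finitely generated abelian groups, so $\Gamma^h(M)$ is finitely generated.

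Next we consider the image. The Whitehead torsion $\tau$ of an element of $\hAut(M,\del M)$ satisfies $\tau=-\overline\tau$, by duality. The group $\Wh(\pi)$ is finitely generated, and the involution acts trivially on it modulo torsion \cite{WallUnits}. So $\tau$ takes finitely many values, and the simple homotopy equivalences form a subgroup of finite index.

This subgroup acts on the simple structure set of $M$ rel.\ boundary, and the stabilizer of the identity is the image of $\Gamma(M)$. The structure set is finite. Indeed, $L_5^s(\ZZ\pi)$ is finite, the normal invariants are $H^2(M,\del M;\ZZ/2)\oplus\ZZ$, and the second summand is detected in $L_4^s(\ZZ\pi)$ by the signature. This proves (1).

Finally, suppose that $M$ is closed. For a finite complex with finite fundamental group, the group of homotopy classes of self-equivalences is finitely generated \cite{Tri} (see also \cite{BKK}). So $\Gamma(M)$ is finitely generated by (1). It has index at most two in $\pi_0\Homeo(M)$, which proves (2).
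\end{proof}

\end{document}
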